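\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}\newcommand{\CC}{\mathbb C}\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\GL}{GL}

\title[General points and generic Gorenstein algebras]{On the minimal resolution of general points\\ and of generic Gorenstein $K$-algebras}
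\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Minimal Resolution Conjecture predicts the graded Betti numbers of general points in $\PP^n$. It fails for certain sets of about $n+\sqrt{2n}$ points, and it holds when the number of points is very large with respect to $n$. We prove that, in characteristic zero, it holds as soon as the number of points exceeds a fixed polynomial in $n$. We also determine the Betti numbers of a generic Artinian Gorenstein algebra of any embedding dimension at least four, when the socle degree is odd and larger than an absolute constant. They are the ones conjectured by Boij, except where a parity obstruction raises one pair of them from $0$ to $1$.
\end{abstract}

\maketitle

\section{Introduction and preliminary results}

Let $K$ be a field of characteristic zero and let $R=K[x_0,\dots,x_n]$. For a graded quotient $A=R/I$ we write $\beta_{i,j}=\dim_K\Tor_i^R(A,K)_j$. The Hilbert function of $A$ determines the sums $\sum_i(-1)^i\beta_{i,j}$, and so it bounds the Betti numbers from below. This paper concerns two conjectures which assert that the bound is attained by the generic member of a family. For $t\ge2$ and $0\le p\le n$ set
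\[
D_p=\binom np\binom{n+t}{n}\frac{t}{t+p}.
\]

Suppose first that $I$ is the ideal of $r$ general points of $\PP^n$, and let $t$ be its initial degree, so that $\binom{n+t-1}{n}\le r<\binom{n+t}{n}$. Apart from $\beta_{0,0}$, the only Betti numbers that can be non-zero are $\beta_{p+1,p+t}$ and $\beta_{p,p+t}$, and their difference is $D_p-r\binom np$. Lorenzini's Minimal Resolution Conjecture \cite{Lo} states that, for each $p$, one of the two vanishes. It is true for $n\le4$ (see \cite{EPSW} for the history), and at the end of the resolution \cite{La}. Hirschowitz and Simpson \cite{HS} proved it for $r$ above a threshold depending on $n$, usually quoted as $6^{n^3\log n}$. On the other hand, it fails for every $n\ge6$, $n\neq9$, for some values $r\le n+\sqrt{2n}+2$ \cite{EP,EPSW}. Our main result confines all failures to ideals of bounded initial degree.

\begin{theoremx}\label{A}
There is an absolute constant $t_0$ with the following property. For every $n$, a general set of $r$ points of $\PP^n$ whose ideal has initial degree $t\ge t_0$ satisfies
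\[
\beta_{p+1,p+t}=\max\Big\{0,\,D_p-r\tbinom np\Big\},\qquad
\beta_{p,p+t}=\max\Big\{0,\,r\tbinom np-D_p\Big\}\qquad(0\le p\le n).
\]
In particular, the Minimal Resolution Conjecture holds for all $r\ge(n+1)^{t_0}$.
\end{theoremx}

The difficulty is that the matrices involved have size exponential in $n$, while they depend on only polynomially many parameters. The first step of the proof is Theorem \ref{approx}, which gives maximal rank outside a narrow window of dimensions, for conditions more general than points. It rests on a moment estimate for non-backtracking products of random projections. That method is in the tradition of \cite{Bo}, and bounds independent of the dimension go back to \cite{Bu,HT}. For large $t$ we use instead the stationarity argument of \AA dlandsvik, Nenashev, and Blomenhofer and Casarotti \cite{BC}. The second step closes the window. We move groups of points onto copies of a nodal curve, and show that each copy lowers the defect by a definite proportion. Specializing points to curves is a familiar device in this subject \cite{EP,FMP}.

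Suppose now that $A$ is a generic Artinian Gorenstein algebra of odd socle degree $s=2t-1$. Boij \cite[Conjecture 3.13]{B99} conjectured that its Betti numbers attain the lower bound. For $s=3$ this follows from Voisin's theorem on general canonical curves \cite{V}. Boij, De Negri, De Stefani and Rossi \cite{BDDR} proved the part concerning the generators of $I$, and used it to compute the rate of $A$. Kunte \cite{Ku} showed that skew-symmetry of the middle map of the resolution produces counterexamples. We prove that, for $t\ge t_0$, this is the only obstruction.

\begin{theoremx}\label{B}
Let $A$ be a generic Artinian Gorenstein $K$-algebra of embedding dimension $n+1\ge4$ and socle degree $2t-1$, with $t\ge t_0$. Then, for $0\le p\le n$,
\[
\beta_{p+1,p+t}=\max\{0,\,D_p-D_{n-p}\},\qquad \beta_{p,p+t}=\max\{0,\,D_{n-p}-D_p\},
\]
unless $n=2p$ and both $p$ and $D_p$ are odd. In that case $\beta_{p+1,p+t}=\beta_{p,p+t}=1$.
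\end{theoremx}

The only other non-zero Betti numbers are $\beta_{0,0}=\beta_{n+1,n+2t}=1$. The constant $t_0$ is effective but very large, and we prove nothing for $t<t_0$.

We recall how both statements become questions about ranks, as in \cite{HS}. Let $E_p=\Omega^p_{\PP^n}(p+t)$ and $Z_p=H^0(E_p)$. By Bott's theorem $Z_p$ is an irreducible $\GL_{n+1}$-module of dimension $D_p$. The wedge product is a perfect pairing $E_p\otimes E_{n-p}\to\cO(2t-1)$. A linear form $F$ on $R_{2t-1}$ defines an Artinian Gorenstein algebra $A_F$. For general $F$ it is compressed \cite{I}, that is, $(A_F)_j=R_j$ for $j<t$.

\begin{lemma}\label{koszul}
The numbers $\beta_{p+1,p+t}$ and $\beta_{p,p+t}$ are the dimensions of the kernel and of the cokernel of
\begin{enumerate}
\item the evaluation map $Z_p\to\bigoplus_{P\in\Gamma}E_p|_P$, for a general set of points $\Gamma$ whose ideal has initial degree $t$;
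\item the map $Z_p\to Z_{n-p}^*$, $\alpha\mapsto F(\alpha\wedge-)$, for a compressed algebra $A_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
In degree $p+t$ the Koszul complex of the algebra agrees with that of $R$ up to the term $\bigwedge^{p+1}R_1\otimes R_{t-1}$. The quotient of this term by the boundaries is $Z_p$. In (1), the rest of the complex is a direct sum of fibres of the Koszul complex on $\PP^n$. In (2), it is dual to the first part of the complex for $n-p$. So its first module of cycles is $\bigoplus E_p|_P$, respectively $Z_{n-p}^*$, and it is exact from there on.
\end{proof}

These generic ranks are defined over $\mathbb Q$, so we assume $K=\CC$ from now on.

\section{The span of general translates of a block}

Let $\PP^n$ be the space of lines in $V=\CC^{n+1}$, with $n\ge4$. Fix $p$ and drop it from $E_p$, $Z_p$ and $D_p$. Set
\[
\rho=\tbinom np,\qquad m=t-1,\qquad d_j=\dim S^jV,\qquad d=d_m,\qquad B=n^5t,\qquad \varepsilon=n^{-7}t^{-3/2}.
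\]
Then $d\le D/\rho\le(n+1)d$. The dual $\cH=Z^*$ is a submodule of $\cA=\bigwedge^{p+1}V\otimes S^mV$. Write $\hat a=a^{\otimes m}$ for $a\in V$. The conditions imposed by a point $P=[a]$ form the $\rho$-dimensional subspace $U_P=(a\wedge\bigwedge^pV)\otimes\hat a$ of $\cH$.

\begin{definition}
A \emph{block} is a subspace $U\subseteq\cH$ such that $\dim U\ge\rho$ and $U\subseteq\bigwedge^{p+1}V\otimes M$ for some $M\subseteq S^mV$ with $\dim M\le B$. In particular $\dim U\le(n+1)B\rho$.
\end{definition}

\begin{theorem}\label{approx}
There is an absolute constant $t_0$ such that the following holds for $t\ge t_0$. Let $U_1,\dots,U_J$ be blocks, among which at most five different subspaces occur, and let $g_1,\dots,g_J\in\GL(V)$ be general. Then the subspaces $g_uU_u$ are independent if $\sum\dim U_u\le(1-\varepsilon)D$, and they span $\cH$ if $\sum\dim U_u\ge(1+\varepsilon)D$.
\end{theorem}

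\subsection{Large degree}
We first give the stationarity argument of \cite{BC} in the form needed here.

\begin{proof}[Proof of Theorem \ref{approx} for $m\ge2n/5$]
Let $B'=(n+1)B\rho$. Suppose that some collection of general translates is dependent. Let $W_i$ be its span after adding $i$ more general translates of each block that occurs in it. We claim that $W_{B'}=\cH$.

For one of these blocks $U$ and general $g$, we have $W_0\cap gU\ne0$. Hence $W_i\cap gU=W_{i+1}\cap gU$ for some $i<B'$. This intersection then does not change when one of the translates spanning $W_i$ is replaced by another general one. So it depends on $g$ only, and does so equivariantly. As $g$ varies, these intersections span a non-zero submodule of $\cH$ contained in $W_i$. The claim follows by irreducibility.

By the claim, a collection of total dimension less than $D-5B'^2$ is independent. Given a collection of total dimension more than $D+5B'^2$, remove $B'$ translates of each block, or all of them if there are fewer. What remains is dependent, so the original collection spans.

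It remains to check that $5B'^2<\varepsilon D$. Stirling's formula gives
\[
d\ge\frac{m^4}{24}\prod_{i=5}^n\Big(1+\frac{2n}{5i}\Big)\ge c\,t^4n^{-5}(2.3)^n
\]
with an absolute $c>0$. For $t_0$ large this exceeds $5(n+1)^2B^22^n/\varepsilon$, as required.
\end{proof}

\subsection{Small degree}
In the rest of the section we assume $m\le2n/5$. Then $t\le n$, $B\le n^6$ and $\varepsilon\ge n^{-9}$. We put $\eta=n^{-\kappa}$, where $\kappa$ is a large absolute constant. We choose $t_0$ after $\kappa$, so that $n$ is large and $d$ exceeds any prescribed power of $1/\eta$.

Let $M_u$ be a space attached to $U_u$ as in the definition of a block. By semicontinuity, we may replace $(U_u,M_u)$ by a Borel-fixed point in the closure of its orbit. Let the $g_u$ be independent Haar distributed unitary matrices. Let $\Pi_u$ and $\Pi$ be the orthogonal projections of $\cA$ onto $g_uU_u$ and $\cH$. Set
\[
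\tau_u=\frac{\dim U_u}{D},\qquad \sigma_u=\frac{\tau_u}{1-\tau_u},\qquad Y_u=\frac{\Pi_u-\tau_u\Pi}{1-\tau_u},\qquad\theta=\sum_u\sigma_u .
\]
Adding or removing blocks, we may assume $1/2\le\theta\le2$. We have $\|Y_u\|\le1$, and Schur's lemma gives $\EE\Pi_u=\tau_u\Pi$. Therefore
\begin{equation}\label{basic}
\EE Y_u=0,\qquad \EE Y_u^2=\sigma_u\Pi,\qquad\EE|Y_u|=2\tau_u\Pi,\qquad\frac1{2nd}\le\sigma_u\le\frac{n^8}{d}.
\end{equation}
We call $u\neq v$ \emph{close} if $\|\Pi_u\Pi_v\|>\eta$, and \emph{far} otherwise.

For unit vectors $a,a'$ let $\Xi_{a,a'}=1\otimes\hat a\,\hat a'^{\,*}$. Given a unit vector $w$, complete it to an orthonormal basis. Let $Q_w$ be the projection of $S^mV$ onto the span of the monomials of degree at least $m/2-1$ in $w$. We also write $Q_w$ for $1\otimes Q_w$. The circle that rescales $w$ and fixes $w^\perp$ grades $\cA$ by \emph{$w$-weight}. On $\bigwedge^{p+1}V$ this weight is $0$ or $1$. Hence
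\begin{equation}\label{weight}
\text{$\im\Xi_{w,a}$ has $w$-weight $\ge m$,\quad and\quad $\im(1-Q_w)$ has $w$-weight $<m/2$.}
\end{equation}

\begin{lemma}\label{est}
Let $\psi\in\cA$ be a unit vector.
\begin{enumerate}
\item There is a complex measure $\mu_u$ on pairs of unit vectors, of total variation at most $n^{20}$, such that $\Pi_u=\int\Xi_{g_ua,g_ua'}\Pi_u\,d\mu_u=\int\Pi_u\Xi_{g_ua,g_ua'}\,d\mu_u$.
\item For every value of $g_v$, the probability that $u$ and $v$ are close is at most $d^{-20}$.
\item For fixed $w$, we have $\EE\|Q_wY_u\psi\|^2\le n^{90}\eta^2\sigma_u$.
\item If $w$ is uniformly distributed and independent of $g_u$, then $\EE\|\Xi_{w,w}Y_uQ_w\psi\|^2\le n^{90}\eta^2d^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $M_u$ is spanned by monomials, and is stable under replacing any variable by the first one. So a unit monomial $e_T\in M_u$ with exponent $(T_0,\dots,T_n)$ satisfies $\prod_{i\ge1}(T_i+1)\le B$. Let $a_z=(z_i\sqrt{T_i/m})_i$, where $|z_i|=1$. The average of $\bar z^T\hat a_z$ over the torus is $\sqrt q\,e_T$, where
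\[
q=\frac{m!}{m^m}\prod_i\frac{T_i^{T_i}}{T_i!}\ge\prod_i(T_i+1)^{-2}\ge(tB)^{-2}.
\]
Thus the projection $\sum e_Te_T^*$ onto $M_u$ has the form $\int\hat a\,\hat a'^{\,*}d\mu_u$, with total variation at most $B(tB)^2\le n^{20}$.

(2) By (1), $\|\Pi_u\Pi_v\|$ is at most $n^{40}$ times an average of quantities $|\langle g_ua,g_va'\rangle|^m$. Their $2l$-th moments equal $1/d_{lm}$. So the probability is at most $(n^{40}/\eta)^{2l}/d_{lm}$. Now
\[
\ln d_{lm}=\sum_{i\le lm}\ln(1+n/i)\ge\Big(1+\frac12+\dots+\frac1l\Big)m\ln(1+n/m),
\]
while $\ln d\le2m\ln(1+n/m)$. Hence $d_{lm}\ge d^{21}$ for an absolute $l$, and (2) follows.

For (3) and (4) we first show that, for unit vectors $a,a',w\in V$ and $\phi\in S^mV$,
\begin{equation}\label{tilt}
\EE\,\|Q_w\widehat{ga}\|^2\,|\langle\widehat{ga'},\phi\rangle|^2\le\eta^2/d .
\end{equation}
For $j\le m$, the module $S^jV\otimes S^mV$ is multiplicity free, with components of shape $(m+j-i,i)$. By the hook formula, the dimension of such a component divided by $d_{m+j}$ is the number of standard tableaux of that shape times $i$ factors. The number of tableaux is at least $2^{i-1}$, and each factor is at least $1/2$ since $2m\le n$. So every component has dimension at least $d_{m+j}/2$. Put $y=|\langle ga,w\rangle|^2$ and $q=2m/(n+2m)\le4/9$. Schur orthogonality gives
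\[
\EE\,y^j|\langle\widehat{ga'},\phi\rangle|^2\le2/d_{m+j}\le2q^j/d .
\]
The number $\|Q_w\widehat{ga}\|^2$ is the probability that a binomial variable with parameters $m,y$ is at least $m/2-1$. So it is at most $\lambda^{1-m/2}(1+(\lambda-1)y)^m$ for $\lambda\ge1$. Taking $\lambda=(1-q)/q$, we bound the left side of \eqref{tilt} by $n(4q(1-q))^{m/2}/d$. Here $4q(1-q)\le8/\sqrt n$ if $m\le\sqrt n$, and $4q(1-q)\le80/81$ always. This proves \eqref{tilt} for $t_0$ large.

(3) Apply (1) on both sides of $\Pi_u$. Then $\|Q_w\Pi_u\psi\|$ is at most $n^{40}$ times an average of quantities $\|Q_w\widehat{g_ua}\|\,\|\Xi_{g_ua',g_ua'}\psi\|$. By \eqref{tilt} their mean squares are at most $\eta^2/d$. The term $\tau_u\Pi$ of $Y_u$ is negligible by \eqref{basic}.

(4) In the same way, $\|\Xi_{w,w}\Pi_uQ_w\psi\|$ is at most $n^{40}$ times an average of quantities $|\langle\hat w,\widehat{g_ua}\rangle|\,\|\Xi_{g_ua',g_ua'}Q_w\psi\|$. The mean square of each is $\langle\psi,(1\otimes\Sigma)\psi\rangle$ for an invariant operator $\Sigma$ on $S^mV$. By \eqref{tilt}, $\tr\Sigma\le\eta^2/d$. So $\Sigma$ is a scalar, and is at most $\eta^2/d^2$. Finally, $\Pi$ preserves weights, so $\Xi_{w,w}\Pi Q_w=\Xi_{w,w}\Pi$ by \eqref{weight}. Hence the term $\tau_u\Pi$ has mean square at most $\tau_u^2/d\le\eta^2/d^2$.
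\end{proof}

Let $k=n^{12}$ and define
\[
W_{u,v}=\sum Y_{u_k}\cdots Y_{u_1},
\]
where the sum runs over the sequences with $u_1=v$ and $u_k=u$ in which consecutive indices are different and far.

\begin{proposition}\label{moment}
We have $\EE\sum_{u,v}\|W_{u,v}\|^2\le D\theta^k/\eta$.
\end{proposition}

\begin{proof}
It is enough to show that $\|\EE\sum W_{u,v}^*W_{u,v}\|\le\theta^k/\eta$. The constants implied in this proof are absolute and do not depend on $\kappa$.

\emph{Step 1: the terms.} The sum consists of products $Y_{u_{2k}}\cdots Y_{u_1}$ over certain words with $u_i\ne u_{i+1}$ for $i\ne k$. The $i$-th \emph{edge} joins the positions $i$ and $i+1$, and the $k$-th edge is \emph{central}. Each non-central edge carries the indicator of the event that its letters are far. A position is \emph{single} if its letter occurs only once. Otherwise it has type F, M or L, according as it is the first, a middle or the last occurrence of its letter.

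A non-central edge is \emph{inner} if it has type FM, FL, MM or ML. On every other non-central edge write the indicator as $1-1_{\rm close}$ and expand. The edges on which $1_{\rm close}$ is chosen are \emph{marked}. A \emph{term} $T$ is a word with a set of marked edges. If a single position touches no marked edge, then $\EE T=0$, and we discard $T$.

An edge $(i,i+1)$ is \emph{regular} if it is non-central and unmarked, its two letters occur exactly twice, and their other occurrences are at positions $j+1$ and $j$ respectively, for some $j$. Let $\chi\ge1$ be the number of irregular edges. We shall prove that
\begin{equation}\label{claim}
\|\EE T\|\le\eta^{c\chi-1}\prod_{u}\sigma_u
\end{equation}
for an absolute $c>0$, where the product is over the different letters of $T$.

\emph{Step 2: \eqref{claim} implies the proposition.} The irregular edges cut the word into $\chi+1$ runs. For a run of length at least two, record the other occurrence of its first letter. For a run of length one, record the first occurrence of its letter. These data determine the word up to renaming letters. Counting also the irregular and the marked edges, there are at most $(2k)^{4\chi}$ patterns.

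A letter which does not occur exactly twice occurs only in runs of length one. So the number of different letters is within $\chi$ of $k$. Summing $\prod\sigma_u$ over the names of the letters therefore gives at most $2^\chi\theta^k$. If $c\kappa\ge49$, the total is at most
\[
\theta^k\eta^{-1}\sum_{\chi\ge1}\big(2(2k)^4\eta^c\big)^\chi\le\theta^k/\eta .
\]

\emph{Step 3: good edges.} Let $\chi_1$ be the number of edges that are marked or inner. Call an edge \emph{plain} if it is non-central, unmarked, and of type FF or LL. Call an irregular edge of type FF \emph{good} if its letters occur exactly twice, and their four occurrences are at distance at least three from the non-plain edges and from the ends of the word. Let $\chi_2$ be the number of good edges. We claim that
\begin{equation}\label{count}
\chi=O(\chi_1+\chi_2+1).
\end{equation}

There are at most $2\chi_1$ single positions. Give the types F, M, L the heights $0,1,2$, and give single positions height $1$. An edge of type MM, or one along which the height increases, is inner or central, or touches a single position. So there are $O(\chi_1+1)$ such edges. The same bound follows for the edges along which the height decreases. Thus there are $O(\chi_1+1)$ non-plain edges, and $O(\chi_1+1)$ positions whose letter does not occur exactly twice. Hence there are $\chi_2+O(\chi_1+1)$ irregular edges of type FF.

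There are as many F positions as L positions. So the numbers of FF edges and of LL edges differ by $O(\chi_1+1)$. Regular edges of the two types correspond to each other, with $O(\chi_1+1)$ exceptions. This proves \eqref{count}.

\emph{Step 4: the basic bound.} Regard operator-valued functions of the $g_u$ as multiplication operators on the space of $\cA$-valued $L^2$ functions. For a set $I$ of letters, let $\EE_I$ be the orthogonal projection that averages over the corresponding variables. Suppose $T=T_l\cdots T_1$. Let $I_j$ be the set of letters involved in $T_j$ but in no earlier factor, and $O_j$ the set of those involved in $T_j$ but in no later factor. Since $\EE_u$ commutes with the factors not involving $u$,
\begin{equation}\label{sweep}
\|\EE T\|\le\prod_j\|\EE_{O_j}T_j\EE_{I_j}\|.
\end{equation}
Note that $\|T_j\EE_I\|^2=\sup\|\EE_I(T_j^*T_j)\|$, the supremum being over the remaining variables. In particular $\|Y_u\EE_u\|=\|\EE_uY_u\|=\sqrt{\sigma_u}$.

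Give a position with letter $u$ the \emph{standard cost} $\sqrt{\sigma_u}$ if it has type F or L, $1$ if it has type M, and $\sigma_u$ if it is single. The product of the standard costs is $\prod\sigma_u$. A position touching no marked edge contributes at most its standard cost to \eqref{sweep}. The indicator on an inner edge contributes at most $1$, since both its letters occur before and after it. We now improve on these costs.

\emph{Step 5: marked and inner edges.} Treat a maximal run of $j$ marked edges as one factor. For each marked edge, either its later position is the first occurrence of a letter, or its earlier position is the last occurrence of a letter. One of the two alternatives holds at least $j/2$ times. Integrating these letters one at a time, in increasing or decreasing order of position, Lemma \ref{est}(2) bounds the contribution of the run by $(d^{-20})^{j/4}$. Its standard cost is at least $(2nd)^{-2j}$. So the run gains a factor $\eta^j$ over its standard cost.

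Now take a maximal run of $j$ inner edges sharing no position with a marked edge. At each of its positions write $Y=|Y|^{1/2}\operatorname{sgn}(Y)|Y|^{1/2}$. We have $|Y_u|^{1/2}=\Pi_u+\sqrt{\sigma_u}(\Pi-\Pi_u)$, so $\||Y_v|^{1/2}|Y_u|^{1/2}\|\le2\eta$ when $u$ and $v$ are far. By \eqref{basic}, each of the two outermost factors contributes at most $\sqrt2$ times the standard cost. So the run gains $(4\eta)^j$.

At most two inner edges touch any given marked edge. Altogether we obtain
\begin{equation}\label{gain1}
\|\EE T\|\le\eta^{\chi_1/6}\prod\sigma_u .
\end{equation}

\emph{Step 6: good edges.} We estimate $T$ a second time. Runs of marked edges are treated as in Step 5, and the indicators on inner edges are bounded by $1$. To each good edge attach the set of positions within distance one of the four occurrences of its letters. Select a fixed proportion of the good edges for which these sets are pairwise disjoint. The modifications below can then be made independently for each selected edge.

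Let $(i,i+1)$ be a selected edge, with letters $u$ and $v$. No indicator involves $u$ or $v$. The operators $\EE(Y_u\otimes Y_u)$ and $\EE(Y_v\otimes Y_v)$ commute with the unitary group, so they preserve the total $w$-weight, for every $w$. We distinguish two cases.

Suppose that the last occurrence of $v$, at position $j$, precedes that of $u$. The position $j+1$ has type L. Its letter $z$ is not $u$, because the edge is irregular. Expand $Y_u$ at position $i$. The term $\tau_u\Pi$ contributes $\sigma_u\le\eta\sqrt{\sigma_u}$. By Lemma \ref{est}(1), the other term is an integral of operators $\Xi_{w,g_ua'}\Pi_u$ with $w=g_ua$, each of which contributes at most $\sqrt{\sigma_u}$. With $Q=Q_w$, \eqref{weight} gives
\[
\big((1-Q)\otimes(1-Q)\big)\,\EE_v(Y_v\otimes Y_v)\,(\Xi_{w,g_ua'}\otimes1)=0 .
\]
So we may insert $Q\otimes1+(1-Q)\otimes Q$ just after the two occurrences of $v$ without changing the expectation. Both insertions lie between the two occurrences of $u$. The first summand produces the factor $QY_v\EE_v$, and the second produces $\EE_zY_zQ$. By Lemma \ref{est}(3), each gains $n^{45}\eta$.

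Suppose instead that the last occurrence of $u$ precedes that of $v$. Expand $Y_v$ at position $i+1$. The term $\tau_v\Pi$ gains $\eta$ as before. The other term is an integral of operators $\Pi_v\Xi_{g_va,w}$ with $w=g_va'$. By the adjoint of the identity above, applied to $u$, we may insert $Q\otimes1+1\otimes Q-Q\otimes Q$ just before the two occurrences of $u$. In the first and third summands, treat $\Pi_v\Xi_{g_va,w}Y_uQ$ as one factor. By Lemma \ref{est}(4) it contributes at most $n^{45}\eta/d$. In the second summand $\|\Pi_v\Xi_{g_va,w}\EE_v\|\le d^{-1/2}$, and the factor $\EE_uY_uQ$ gains $n^{45}\eta$. In all summands, an insertion before the last occurrence of $u$ lies between the two occurrences of $v$.

Taking into account the total variation of the measures and \eqref{basic}, each selected edge gains $n^{70}\eta\le\eta^{1/2}$, provided $\kappa\ge140$. Hence $\|\EE T\|\le\eta^{c'\chi_2}\prod\sigma_u$ for an absolute $c'>0$. Together with \eqref{count} and \eqref{gain1}, this proves \eqref{claim}.
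\end{proof}

\begin{proof}[Proof of Theorem \ref{approx} for $m\le2n/5$]
We have $J\le4nd$, and both $J$ and $D$ are at most $8^n$. By Lemma \ref{est}(2) and Proposition \ref{moment}, we can choose the $g_u$ so that all pairs are far and
\[
S:=\sum_{u,v}\|W_{u,v}\|^2\le2\cdot8^nn^\kappa\,\theta^k .
\]

Suppose that $\sum\xi_u=0$, with $\xi_u\in g_uU_u$ not all zero. Since $Y_u\xi_u=\xi_u$, we have $\xi_u=-Y_u\sum_{v\ne u}Y_v\xi_v$. Iterating, we get $\xi_u=\pm\sum_vW_{u,v}\xi_v$, and so $S\ge1/J$. If $\sum\tau_u\le1-\varepsilon$, then $\theta\le1-\varepsilon/2$ and $\theta^k\le\exp(-n^3/2)$. This is a contradiction.

Suppose that $0\ne\psi\in\cH$ is orthogonal to all $g_uU_u$. Then $Y_u\psi=-\sigma_u\psi$, and so $S\ge J^{-2}(\theta-\max\sigma_u)^{2k}$. If $\sum\tau_u\ge1+\varepsilon$, then $(\theta-\max\sigma_u)^2/\theta\ge1+\varepsilon/2$. This is again a contradiction.

Independence and spanning are Zariski open conditions, so the theorem follows.
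\end{proof}

\section{The minimal resolution of general points}

We keep the notation introduced before Theorem \ref{approx}, and enlarge $t_0$ when necessary.

\subsection{A nodal curve}
Let $\Lambda=\bigwedge^p\CC^n$, with its standard basis $e_I$, and let $\ell=2n^2+\binom n2$. Choose $h_1,\dots,h_\ell\in\GL_n$ as follows.
\begin{itemize}
\item First take the $n^2$ matrices $1+E_{ij}$, ordered so that the products $\prod(1+\mu_{ij}E_{ij})$ are dense in $\GL_n$.
\item Then take the $\binom n2$ diagonal matrices with two entries $-1$ and all others $1$.
\item Then repeat the first list.
\end{itemize}
Let $\cT\subseteq\operatorname{End}\Lambda$ be the closure of the set of products
\begin{equation}\label{product}
(\lambda_\ell+\mu_\ell\textstyle\bigwedge^ph_\ell)\cdots(\lambda_1+\mu_1\bigwedge^ph_1),\qquad\lambda_i,\mu_i\in\CC .
\end{equation}

For non-zero numbers $\omega_{ij}$ with $i\le j$, put $\omega^I=\prod_{i\le j,\ i,j\in I}\omega_{ij}$ and $\Theta_\omega e_I=\omega^Ie_I$. Observe that $\bigwedge^p(1+\mu E_{ij})$ is affine in $\mu$. Observe also that the middle factors of \eqref{product} give every $\Theta_\omega$, up to the action of a diagonal matrix. Hence $\cT$ contains $\bigwedge^pu\cdot\Theta_\omega\cdot\bigwedge^pu'$ for all $u,u'\in\GL_n$. Moreover,
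\begin{equation}\label{sidon}
\text{the monomial $\omega^I\omega^{I'}$ determines the unordered pair $\{I,I'\}$.}
\end{equation}
Indeed, the exponents of the $\omega_{ii}$ give the intersection and the symmetric difference. The other exponents show how the symmetric difference is divided.

The next lemma uses random diagonal phases in the way they are used to construct unitary designs \cite{NHMW}.

\begin{lemma}\label{mix}
Let $N\subseteq\Lambda$ and $N'\subseteq\Lambda^*$ have dimension at least $c$. Then there is $\Theta\in\cT$ such that the pairing $\langle\xi,\Theta e\rangle$ on $N'\times N$ has rank at least $c/(2n+2)$.
\end{lemma}

\begin{proof}
We may assume that both dimensions equal $c>0$. Identify $N'$ with a subspace of $\Lambda$ through the Hermitian product. Let $P$ and $P'$ be the projections onto independent Haar translates of $N$ and $N'$ under $U(n)$. Let the $\omega_{ij}$ be independent and uniform on the unit circle, and put $G=P'\Theta_\omega P$. Then $\EE\tr G^*G=c^2/\rho$. By \eqref{sidon},
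\[
\EE\tr(G^*G)^2\le\EE\sum_{I,I'}\big(P_{II}P_{I'I'}|P'_{II'}|^2+P'_{II}P'_{I'I'}|P_{II'}|^2\big).
\]
The vector $e_I\otimes e_I$ lies in the irreducible module of shape $(2^p)$. This module has dimension $\frac1{p+1}\binom np\binom{n+1}p\ge\rho^2/(n+1)$. So $\EE P_{II}^2\le(n+1)c^2/\rho^2$, and likewise for $P'$. Therefore $\EE\tr(G^*G)^2\le(2n+2)c^3/\rho^2$. The lemma follows from the inequality $(\tr G^*G)^2\le\operatorname{rank}(G)\,\tr(G^*G)^2$.
\end{proof}

Let $X$ be the nodal curve with the following $5\ell+1\le16n^2$ components, all isomorphic to $\PP^1$. There are $2\ell$ \emph{forks} $F_1,F_1',\dots,F_\ell,F_\ell'$, each with three nodes, and $3\ell+1$ \emph{links}. Two links join $F_i$ to $F_i'$, and one link joins $F_i'$ to $F_{i+1}$. Finally, a link $C_0$ is attached to $F_1$, and a link $C_\infty$ to $F_\ell'$.

Let $\cV$ be the bundle on $X$ obtained by gluing copies of $\CC^n\otimes\cO(1)$ in the following way. The dual bundle is glued by the identity at all nodes, except at one node of one link from $F_i$ to $F_i'$, where it is glued by $h_i$. A section of $\cV$ can be prescribed freely on the forks. It then extends to each link, uniquely except on $C_0$ and $C_\infty$.

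A general linear map $V\to H^0(\cV)$ generates $\cV$. It defines a morphism $f\colon X\to\PP^n$ with $f^*T_{\PP^n}(-1)=\cV$, which embeds each component as a rational normal curve. On each component, $f^*E=\bigwedge^p\cV^*\otimes f^*\cO(t)$ is $\Lambda\otimes\cO(\nu)$, with $\nu=nt-p$. Set
\[
H=H^0(X,f^*E),\qquad b=(5\ell+1)\nu-\ell\le B.
\]

\begin{lemma}\label{onto}
For general $f$, the restriction map $Z\to H$ is surjective.
\end{lemma}

\begin{proof}
Call two components \emph{near} if they meet, or if they are links meeting a common fork. Each component is near at most six others. Every section of $\cV$ on the union of two near components extends to $X$. So their images are general rational normal curves, subject only to passing through a common point when the components meet. They therefore intersect only at that point, and have different tangents there.

Let $X_C$ be the union of the components other than $C$ which are not near $C$. Sections of $\cV$ can be changed arbitrarily on $C$ without being changed on $X_C$. So $f(C)$ is a general translate with respect to $f(X_C)$. For $n\ge4$ we have
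\[
\binom{n+100}{n}-16n^2(100n+1)>\binom{n+99}{n}.
\]
Hence the forms of degree $100$ vanishing on $f(X_C)$ have no common factor. Their base locus has codimension at least two, and $f(C)$ avoids it.

Order the components, and let $\Delta_C$ be the divisor of the nodes joining $C$ to earlier components. It suffices to show that every element of $H^0(C,f^*E(-\Delta_C))$ comes from a section of $E$ vanishing on the earlier components. Multiply the forms above by quadrics containing the earlier components near $C$, one for each. General combinations of these products give two forms, of some degree $e\le112$, which vanish on all earlier components and whose common zero divisor on $C$ is $\Delta_C$. Since $t$ is large, multiplication by these two forms maps $H^0(C,E(-e))^{2}$ onto $H^0(C,E(-\Delta_C))$.

Finally, $H^0(\PP^n,E(-e))\to H^0(C,E(-e))$ is surjective. Indeed, $C$ is projectively normal, and the kernel of $\bigwedge^{p+1}V^*\otimes\cO(t-e-1)\to E(-e)$ restricts on $C$ to a sum of line bundles of non-negative degree.
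\end{proof}

Fix a general point $y\in C_0$, and identify the fibre of $f^*E$ at $y$ with $\Lambda$.

\begin{lemma}\label{limit}
We have $\dim H=(b+1)\rho$. There are injective maps $s_1,s_2\colon\Lambda\to H$ with independent images such that, for each $\Theta\in\cT$, the map $s_1+s_2\Theta$ is a limit of maps $L_\Delta\colon\Lambda\to H$ with the following properties.
\begin{enumerate}
\item The divisor $\Delta$ consists of $b$ distinct smooth points of $X$, different from $y$, and evaluation of $H$ on $\Delta+y$ is bijective.
\item The image of $L_\Delta$ is $H^0(f^*E(-\Delta))$, and the value of $L_\Delta(e)$ at $y$ is a fixed non-zero multiple of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ have $\nu-1$ points on each $F_i'$ and $\nu$ points on every other component. Consider a section of $f^*E$ vanishing on $\Delta$. On a component other than the $F_i'$, it is a fixed scalar polynomial times a vector of $\Lambda$. On $F_i'$ its values at two nodes are free, and its value at the third node is a combination of these with non-zero coefficients.

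Hence the section is determined by its vector $e$ on $C_0$, which is arbitrary. Its vector on $C_\infty$ is $\Theta e$, where $\Theta$ is a product \eqref{product}. Moving the points of $\Delta$ on the two links from $F_i$ to $F_i'$ gives a dense set of values of $(\lambda_i,\mu_i)$. Since $X$ has $6\ell$ nodes, $f^*E(-\Delta)$ has Euler characteristic $\rho$. So its $H^1$ vanishes, which gives $\dim H$ and property (1).

Choose coordinates $z$ on $C_0$ and $C_\infty$ that vanish at the nodes. Let one point of $\Delta$ on each of these two components be $z=\delta$, and let $\phi_0,\phi_\infty$ be the polynomials defining the other points. The section is $(z-\delta)\phi_0\,e$ on $C_0$ and $(z-\delta)\phi_\infty\,\Theta e$ on $C_\infty$, with $\Theta$ independent of $\delta$. On the other components it is $O(\delta)$. Let $\delta\to0$. We obtain $s_1+s_2\Theta$, where $s_1(e)=z\phi_0e$ on $C_0$ and $s_2(e)=z\phi_\infty e$ on $C_\infty$, both extended by zero.
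\end{proof}

\subsection{Betti numbers of general points}
By Lemma \ref{onto} we may regard $H^*$ as a subspace of $\cH$. It is spanned by the $U_P$ with $P\in f(X)$. The corresponding vectors $\hat a$ span a space of dimension at most $16n^3t\le B$. So every subspace of $H^*$ of dimension at least $\rho$ is a block.

\begin{theorem}\label{exact}
Let $n\ge4$ and $t\ge t_0$. Let $U'$ be a block, and suppose that $|\dim U'+r\rho-D|<\rho$. Then, for general points $P_1,\dots,P_r$, the sum map $U'\oplus U_{P_1}\oplus\dots\oplus U_{P_r}\to\cH$ has maximal rank.
\end{theorem}

\begin{proof}
Let $\mathcal X$ be the closure, in the Grassmannian, of the set of direct sums of $b$ spaces $U_P$. It is irreducible and stable under $\GL(V)$. Inside $H^*$ consider the blocks
\[
U^+=H^*,\qquad U_\Theta=\im(s_1+s_2\Theta)^\perp,\qquad U^0=(\im s_1)^\perp,\qquad U^-=(\im s_1+\im s_2)^\perp .
\]
By Lemma \ref{limit}, $U_\Theta\in\mathcal X$ for all $\Theta\in\cT$. In particular $U^0\in\mathcal X$.

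Let $J=\lfloor r/b\rfloor$. For $0\le i\le J$, consider the collection consisting of $i$ general members of $\mathcal X$, $J-i$ general translates $g_jU^0$, a general translate of $U'$, and $r-Jb$ general spaces $U_P$. Let $\Phi$ be the sum map of this collection. Let $\mathcal R=\ker\Phi$, let $N\subseteq Z$ be the annihilator of $\im\Phi$, and put $c_i=\min\{\dim\mathcal R,\dim N\}$. By semicontinuity $c_i$ is non-increasing in $i$. We have to show that $c_J=0$.

Each translate $g_jU^0$ gives two linear maps.
\begin{itemize}
\item The map $\mathcal R\to\Lambda^*$ sends $\xi$ to $s_2^T(g_j^{-1}\xi_j)$, where $\xi_j$ is the component of $\xi$ in $g_jU^0$. It kills $\xi$ exactly when $\xi_j\in g_jU^-$.
\item The map $N\to\Lambda$ sends $\alpha$ to the vector $e$ with $(g_j^{-1}\alpha)|_X=s_1(e)$. It kills $\alpha$ exactly when $\alpha$ annihilates $g_jU^+$.
\end{itemize}

Put $J_1=\lceil\varepsilon D/\rho\rceil+1$, and suppose that $J-i\ge2J_1$. Choose any $J_1$ of the translates $g_jU^0$. If we replace them by the $g_jU^-$, the collection becomes independent. If we replace them by the $g_jU^+$, it spans. This follows from Theorem \ref{approx} after specializing the $i$ members of $\mathcal X$ to translates of $U^0$. So any $J_1$ of the maps on $\mathcal R$ are jointly injective, and the same holds for $N$. In each of the two families, fewer than $J_1$ maps can therefore have rank less than $c_i/J_1$. Hence for some $j$ both maps have rank at least $c_i/J_1$.

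For this $j$, replace $g_jU^0$ by $g_jU_{z\Theta}$, with $z$ small. Choose $\zeta\colon\Lambda^*\to H^*$ with $s_1^T\zeta=1$ and $s_2^T\zeta=0$. Then $U_{z\Theta}$ is the image of $U^0$ under $\xi\mapsto\xi-z\,\zeta\Theta^Ts_2^T\xi$. So $\Phi$ changes to $\Phi+z\Phi'$. Up to sign, the pairing that $\Phi'$ induces on $\mathcal R\times N$ is the pullback, by the two maps above, of the pairing $\langle-,\Theta-\rangle$ on $\Lambda^*\times\Lambda$. The rank of $\Phi$ increases by at least the rank of this pairing. By Lemma \ref{mix} we get
\[
c_{i+1}\le\Big(1-\frac1{(2n+2)J_1}\Big)c_i .
\]

Since $c_0\le D$, it is enough to have $J\ge J_1\big((2n+2)\ln D+4\big)$. For $t_0$ large we have $J\ge D/(2B\rho)$ and $J_1\le2\varepsilon D/\rho$. Also $\ln D\le n\ln(2t+2)$, so $(2n+2)\ln D+4\le6n^2\ln t$. The required inequality therefore follows from $24\ln t\le\sqrt t$.
\end{proof}

\begin{corollary}\label{points}
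Let $t\ge t_0$. For all $n$, $p$ and $r$, the evaluation map $Z_p\to\bigoplus_{P\in\Gamma}E_p|_P$ at $r$ general points has maximal rank. Consequently Theorem \ref{A} holds.
\end{corollary}

\begin{proof}
Let $n\ge4$. Theorem \ref{exact}, with $U'=U_P$, gives surjectivity for $r=\lfloor D/\rho\rfloor$ and injectivity for $r=\lceil D/\rho\rceil$. The other values of $r$ follow. For $n\le3$, the statement for all large $t$ is the theorem of Hirschowitz and Simpson \cite{HS}, and we enlarge $t_0$ accordingly. Theorem \ref{A} now follows from Lemma \ref{koszul}, together with the inequality $\binom{n+t_0}{n}\le(n+1)^{t_0}$.
\end{proof}

\section{The minimal resolution of a generic Gorenstein $K$-algebra}

By Lemma \ref{koszul} and semicontinuity, it is enough to find for each $p$ one linear form $F$ such that the pairing $F(\alpha\wedge\alpha')$ on $Z_p\times Z_{n-p}$ has the predicted rank. We take for $F$ a linear combination of evaluations at points.

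\begin{proof}[Proof of Theorem \ref{B}]
Suppose first that $n\ne2p$. By symmetry we may assume $p>n-p$. There is an integer $r$ with $D_p\le r\rho\le D_{n-p}$, because $(D_{n-p}-D_p)/\rho\ge\binom{n+t}{n}t/(n+t)^2\ge1$. By Corollary \ref{points}, evaluation at $r$ general points is injective on $Z_p$ and surjective on $Z_{n-p}$. If $F$ is the sum of the evaluations at these points, then $Z_p\to Z_{n-p}^*$ is injective, as required.

Now let $n=2p$, so that $n\ge4$. The form on $Z$ is symmetric if $p$ is even and skew-symmetric if $p$ is odd. So its corank is at least one when $p$ and $D$ are odd. We must find $F$ of corank at most one in that case, and of corank zero otherwise.

Write $D=r\rho+\dim H-c$ with $0\le c<\rho$. Since $\rho=\binom{2p}{p}$ is even, $c\equiv D\pmod2$. Let $\Gamma$ be a set of $r$ general points, and let $N\subseteq Z$ be the space of sections vanishing on $\Gamma$. For each set $S$ of $c$ basis vectors of $\Lambda$, apply Theorem \ref{exact} to the block $s_2(\langle S\rangle)^\perp\subseteq H^*$. It shows that $Z\to\bigoplus_\Gamma E|_P$ is surjective, and that $N$ embeds in $H$ as a complement of $s_2(\langle S\rangle)$. So the annihilator $N^\perp\subseteq H^*$ maps isomorphically, under $s_2^T$, onto a $c$-dimensional subspace $N'\subseteq\Lambda^*$. All the Pl\"ucker coordinates $\pi_S$ of $N'$ are non-zero.

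Take $\Delta$ as in Lemma \ref{limit}, and put
\[
F=\lambda\sum_{P\in\Gamma}\mathrm{ev}_P+\sum_{P\in\Delta+y}\lambda_P\,\mathrm{ev}_{f(P)} .
\]
The first sum induces a non-degenerate form on $Z/N$. If all $\lambda_P\neq0$, the second sum induces a non-degenerate form $\gamma$ on $H$. Letting $\lambda\to\infty$, we see that the generic corank on $Z$ is at most the corank of $\gamma$ on $N$. The latter equals the corank of the inverse form $\gamma^{-1}$ on $N^\perp$.

Let $\wedge$ denote the wedge pairing on $\Lambda^*$. As $\lambda_y\to0$, a multiple of $\gamma^{-1}$ tends to the form $L_\Delta^T\xi\wedge L_\Delta^T\xi'$. Let $L_\Delta$ tend to $s_1+z\,s_2\Theta_\omega$, and then let $z\to\infty$. We conclude that the generic corank on $Z$ is at most the corank, on $N'$, of the form
\[
\sum_I\pm\,\omega^I\omega^{I^c}\xi_I\,\xi'_{I^c},
\]
where $I^c$ is the complement of $I$.

By \eqref{sidon}, we can specialize the $\omega_{ij}$ to powers of one variable so that the monomials $\omega^I\omega^{I^c}$ have different degrees for different pairs $\{I,I^c\}$. Put $S^*=\{I^c:I\in S\}$. By the Cauchy--Binet formula, the determinant of the form on $N'$ is
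\[
\sum_{|S|=c}\pm\,\pi_S\,\pi_{S^*}\prod_{I\in S}\omega^I\omega^{I^c}.
\]
Let $S_0$ be the union of the $\lfloor c/2\rfloor$ pairs of highest degree. There are three cases.
\begin{itemize}
\item If $c$ is even, the only term of top degree is the one with $S=S_0$. So the determinant is non-zero.
\item If $c$ is odd and $p$ is even, the terms of top degree come from $S_0\cup\{I\}$ and $S_0\cup\{I^c\}$, where $\{I,I^c\}$ is the next pair. They are equal because the form is symmetric. So the determinant is again non-zero.
\item If $c$ and $p$ are odd, choose a hyperplane of $N'$ on which the coordinates in $S_0$ are independent. The argument of the first case shows that the form is non-degenerate on it. So the corank on $N'$ is one.\qedhere
\end{itemize}
\end{proof}

\begin{remark}
The bigraded Poincar\'e series of $K$ over a compressed Gorenstein algebra $A$ of socle degree at least four is an explicit rational function of the Betti numbers of $A$ over $R$ \cite[Proposition 2.4]{BDDR}. So for $t\ge t_0$, Theorem \ref{B} determines every graded Betti number of $K$ over the generic algebra $A$, and not only the rate of $A$.
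\end{remark}

\begin{remark}
Some lower bound on $t$ is necessary in Theorem \ref{A}, because the counterexamples of \cite{EP,EPSW} have $t=2$. We do not know whether $t_0=3$ suffices in either theorem.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BC} A.~T. Blomenhofer and A. Casarotti, \emph{Nondefectivity of invariant secant varieties}, arXiv:2312.12335; and \emph{On defectivity of joins, reducible secants and Fr\"oberg's conjecture}, arXiv:2509.10443.
\bibitem{B99} M. Boij, \emph{Betti numbers of compressed level algebras}, J. Pure Appl. Algebra 134 (1999), 111--131.
\bibitem{BDDR} M. Boij, E. De Negri, A. De Stefani and M.~E. Rossi, \emph{On the rate of generic Gorenstein $K$-algebras}, arXiv preprint (2023).
\bibitem{Bo} C. Bordenave, \emph{A new proof of Friedman's second eigenvalue theorem and its extension to random lifts}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Bu} A. Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann. 319 (2001).
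\bibitem{EP} D. Eisenbud and S. Popescu, \emph{Gale duality and free resolutions of ideals of points}, Invent. Math. 136 (1999).
\bibitem{EPSW} D. Eisenbud, S. Popescu, F.-O. Schreyer and C. Walter, \emph{Exterior algebra methods for the Minimal Resolution Conjecture}, Duke Math. J. 112 (2002).
\bibitem{FMP} G. Farkas, M. Musta\c t\u a and M. Popa, \emph{Divisors on $\mathcal M_{g,g+1}$ and the Minimal Resolution Conjecture for points on canonical curves}, arXiv:math/0104187.
\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{Random matrices and $K$-theory for exact $C^*$-algebras}, Doc. Math. 4 (1999).
\bibitem{HS} A. Hirschowitz and C. Simpson, \emph{La r\'esolution minimale de l'id\'eal d'un arrangement g\'en\'eral d'un grand nombre de points dans $\PP^n$}, Invent. Math. 126 (1996).
\bibitem{I} A. Iarrobino, \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. 285 (1984).
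\bibitem{Ku} M. Kunte, \emph{Gorenstein modules of finite length}, arXiv:0807.2956.
\bibitem{La} F. Lauze, \emph{Rang maximal pour $T_{\PP^n}$}, arXiv:alg-geom/9506010.
\bibitem{Lo} A. Lorenzini, \emph{The minimal resolution conjecture}, J. Algebra 156 (1993).
\bibitem{NHMW} Y. Nakata, C. Hirche, C. Morgan and A. Winter, \emph{Unitary $2$-designs from random $X$- and $Z$-diagonal unitaries}, J. Math. Phys. 58 (2017).
\bibitem{V} C. Voisin, \emph{Green's generic syzygy conjecture for curves of even genus lying on a K3 surface}, J. Eur. Math. Soc. 4 (2002), 363--404; and \emph{Green's canonical syzygy conjecture for generic curves of odd genus}, Compos. Math. 141 (2005), 1163--1190.
\end{thebibliography}

\end{document}
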